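# Counterexamples to the generalized Nandakumar–Ramana Rao conjecture via equivariant obstruction theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** The generalized Nandakumar–Ramana Rao conjecture asserts that a convex body in $\mathbb R^d$ can be cut into any number $n$ of convex pieces of equal measure on which $d-1$ given continuous functions take equal values. It was proved for prime powers $n$ by Karasev, Hubard and Aronov and by Blagojević and Ziegler. For other $n$ their topological argument is known to break down, which does not decide the conjecture.

We split the test space into two summands. The first keeps the zeros of the test map away from the locus where two partitions have a common piece. This rests on a rank bound for the walls of an arbitrary convex partition. On the remaining zeros every equivariant map comes from functions on convex bodies, and equivariant obstruction theory provides a map without zeros.

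It follows that the conjecture is false for every $n$ that is not a prime power, in every dimension $d>(n-2)^3+6(n-1)$, and for every convex body and measure.

## 1. Introduction

### 1.1. The Nandakumar–Ramana Rao problem

In 2006, Nandakumar and Ramana Rao asked whether every convex polygon can be cut into $n$ convex pieces of equal area and equal perimeter; see [14]. They solved the case $n=2$, and Bárány, Blagojević and Szűcs [4] solved the case $n=3$. Subsequent work led to a much more general statement.

Let $\mathcal K^d$ be the space of convex bodies in $\mathbb R^d$ (compact convex sets with non-empty interior), with the Hausdorff metric. A *convex partition* of $K\in\mathcal K^d$ is a tuple $P=(P_1,\dots,P_n)$ of convex bodies, its *cells*, with union $K$ and pairwise disjoint interiors. Let $\mu$ be an absolutely continuous probability measure on $K$. We call $P$ an *equipartition* if $\mu(P_i)=1/n$ for all $i$. It *equalizes* a family $\Phi$ of functions on $\mathcal K^d$ if $\varphi(P_1)=\dots=\varphi(P_n)$ for all $\varphi\in\Phi$.

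**The generalized Nandakumar–Ramana Rao conjecture** (see [7]). *Let $d,n\ge2$. For all $K$ and $\mu$, and any $d-1$ continuous functions $\mathcal K^d\to\mathbb R$, some equipartition of $K$ into $n$ cells equalizes these functions.*

Karasev, Hubard and Aronov [11] and Blagojević and Ziegler [8] proved this when $n$ is a prime power. For arbitrary $n$ it holds when all the functions are measures, by Soberón [16] and [11]. Akopyan, Avvakumov and Karasev [2] proved it for arbitrary $n$ in the plane, and in higher dimensions when all functions but one are measures. They also explain why their method does not reach two non-additive functions.

To our knowledge, no counterexample was known for any $d$ and $n$.

### 1.2. The standard scheme and a split scheme

Let $W_n=\{y\in\mathbb R^n:\sum y_i=0\}$. The proofs in [8, 11] parametrize equipartitions by power diagrams, and then exclude an $\mathfrak S_n$-equivariant map
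$$F(\mathbb R^d,n)\longrightarrow S(W_n^{\oplus(d-1)})$$
from the configuration space of $n$ points. If $n$ is not a prime power, such a map exists [8]. Blagojević and Sadovek [7] showed that the scheme based on iterated power diagrams also fails for these $n$.

Two difficulties separate such a map from a counterexample. First, a counterexample has to deal with all convex partitions, and not only with power diagrams. Second, the $i$-th coordinate of an equivariant map may depend on the whole partition, whereas $\varphi(P_i)$ depends on one cell.

Our argument has some resemblance to the work of Blagojević, Frick, Haase and Ziegler [5] on hyperplane partitions. There the test space has an auxiliary summand, surplus dimensions are used up by auxiliary masses, and obstruction theory is applied relative to a degenerate locus on which the test map has no zeros. In [5] the obstruction is non-zero and produces partitions. We work in the opposite direction, with the target sphere
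$$S(W_n^{\oplus r})*S(W_n^{\oplus2})=S(W_n^{\oplus r}\oplus W_n^{\oplus 2}).$$

- The degenerate locus consists of pairs of distinct partitions with a common cell. A rank bound for walls limits its dimension.
- Generic auxiliary masses and functions, $r$ in total, give a test map to the first summand that has no pair of zeros in this locus.
- Every equivariant map from the zero set to the second summand is then induced by two functions. A map without zeros exists by a theorem of Avvakumov, Karasev and Skopenkov [3].

The passage from an equivariant map to a geometric counterexample has a precedent in the topological Tverberg problem, through the work of Özaydin [15], Mabillard and Wagner [13], and Blagojević, Frick and Ziegler [6]. Our argument needs no Whitney trick.

### 1.3. Statement of the main results

By a *mass* on $K$ we mean a measure $\nu$ with a continuous positive density on $K$. We regard it as the continuous function $C\mapsto\nu(C\cap K)$ on $\mathcal K^d$.

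**Definition 1.1.** Fix $K$, $\mu$ and $n$. A finite family $\Phi$ of continuous functions on $\mathcal K^d$ is *separating* if any two equipartitions that equalize $\Phi$ and have a common cell agree up to the order of their cells.

**Example 1.2.** Let $K$ be a disc, $\mu$ its normalized area, and $n=4$. After a cut along a diameter, the two halves can be bisected independently and in many ways. So the empty family is not separating.

**Theorem 1.3.** *Let $n\ge3$ and $a,b\ge0$ be integers with*
$$a+b\le d\qquad\text{and}\qquad b>(n-2)^3+(2n-3)(d-a-b).\tag{1}$$
*For every $K\in\mathcal K^d$ and every $\mu$ there is a separating family that consists of $a$ masses and $b$ continuous functions.*

Outside the prime power case, two further functions remove all solutions.

**Theorem 1.4.** *Assume (1), and assume that $n$ is not a prime power. For every $K\in\mathcal K^d$ and every $\mu$ there is a family of $a$ masses and $b+2$ continuous functions that no equipartition into $n$ cells equalizes.*

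Put $t(n):=(n-2)^3+6(n-1)$.

**Theorem 1.5.** *Let $n\ge 2$ not be a prime power, and let $d>t(n)$. For every $K\in\mathcal K^d$ and every $\mu$ the following hold.*

1. *There are $d-1$ continuous functions that no equipartition into $n$ cells equalizes. All but $t(n)$ of them can be taken to be masses.*
2. *There is also such a family with only $\Big\lfloor\frac{(2n-3)d+(n-2)^3}{2n-2}\Big\rfloor+3$ continuous functions.*

The first instance is $n=6$, $d=95$. By (1), the theorem of [2] on one non-additive function cannot be extended to $t(n)$ such functions, a number independent of $d$. By (2), the conjectured number $d-1$ is too large by a constant factor as $d\to\infty$. Together with [8, 11], the theorem determines the values of $n$ for which the conjecture is true.

**Corollary 1.6.** *The generalized Nandakumar–Ramana Rao conjecture holds for $n$ cells in all dimensions if and only if $n$ is a prime power.*

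The perimeter of a cell depends only on its shape. Imposing this condition on the functions does not rescue the conjecture.

**Corollary 1.7.** *Let $n$ and $d$ be as in Theorem 1.5. Let $K\in\mathcal K^d$ have a real-analytic boundary and no isometric symmetry other than the identity. Then there are $d-1$ continuous, isometry-invariant functions on $\mathcal K^d$ that no convex partition of $K$ into $n$ cells of equal volume equalizes.*

Close analytic approximations of a simplex with pairwise different edge lengths are examples of such bodies.

Our results do not decide the conjecture in dimensions $3\le d\le t(n)$, nor for specific functions such as the intrinsic volumes.

## 2. The configuration space/test map scheme and equivariant obstruction theory

Throughout, $K$, $\mu$ and $n\ge3$ are fixed.

### 2.1. The configuration space

Let $X$ be the set of convex bodies $C\subseteq K$ with $\mu(C)=1/n$, and let $\mathcal P\subseteq X^n$ be the set of all equipartitions. Write $\delta(C,C')=\operatorname{vol}(C\triangle C')$.

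**Lemma 2.1.** *The spaces $X$ and $\mathcal P$ are compact, and the metric $\delta$ induces the topology of $X$.*

*Proof.* Since $\mu$ is absolutely continuous, the volumes of the members of $X$ have a positive lower bound. By the Blaschke selection theorem, a sequence in $X$ therefore has a subsequence converging to a convex body. Hausdorff convergence of convex bodies implies convergence in $\delta$, so the limit lies in $X$. Thus $X$ is compact, and the continuous bijection $X\to(X,\delta)$ is a homeomorphism.

The set $\mathcal P$ is defined in $X^n$ by the closed conditions $\operatorname{vol}(P_i\cap P_j)=0$ for $i\ne j$ and $\sum\operatorname{vol}P_i=\operatorname{vol}K$. ∎

By Tietze's theorem, continuous functions on closed subsets of $X$ extend to $\mathcal K^d$. All Lipschitz conditions and Hausdorff dimensions in powers of $X$ refer to $\delta$.

### 2.2. The group action and the test maps

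The group $\mathfrak S_n$ acts freely on $\mathcal P$ by $(\sigma P)_i=P_{\sigma^{-1}(i)}$. It acts by the same rule on
$$W_n^{\oplus r}=\Big\{(y_1,\dots,y_n)\in(\mathbb R^r)^n:\sum y_i=0\Big\}.$$
A family $\Phi$ of $r$ continuous functions, viewed as a map $\mathcal K^d\to\mathbb R^r$, has the equivariant test map
$$\psi_\Phi\colon\mathcal P\to W_n^{\oplus r},\qquad P\mapsto\Big(\Phi(P_i)-\tfrac1n\sum_j\Phi(P_j)\Big)_{i=1}^n.$$
Its zero set $\Sigma_\Phi$ consists of the equipartitions that equalize $\Phi$. This is a compact free $\mathfrak S_n$-space.

For a second family $\chi$ we have $\psi_{\Phi\cup\chi}=\psi_\Phi\oplus\psi_\chi$. The first summand already avoids the origin outside $\Sigma_\Phi$, so the second needs to be controlled only on $\Sigma_\Phi$. If $\Phi$ is separating, it can be prescribed there at will.

**Proposition 2.2.** *Let $\Phi$ be separating, and let $\theta\colon\Sigma_\Phi\to W_n^{\oplus q}$ be continuous and equivariant. Then there is a family $\chi$ of $q$ continuous functions on $\mathcal K^d$ with $\psi_\chi|_{\Sigma_\Phi}=\theta$.*

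*Proof.* Let $X_\Phi\subseteq X$ be the image of the map
$$\Sigma_\Phi\times\{1,\dots,n\}\to X,\qquad (P,i)\mapsto P_i.$$
Define $\chi\colon X_\Phi\to\mathbb R^q$ by $\chi(P_i):=\theta_i(P)$. If $P_i=Q_j$ with $P,Q\in\Sigma_\Phi$, then $Q=\sigma P$ for some $\sigma$, because $\Phi$ is separating. Necessarily $\sigma^{-1}(j)=i$, so $\theta_j(Q)=\theta_i(P)$. Hence $\chi$ is well defined.

A continuous surjection of compact metric spaces is a quotient map, so $\chi$ is continuous. Extend it to $\mathcal K^d$. Since $\sum_i\theta_i(P)=0$, we get $\psi_\chi(P)=\theta(P)$ on $\Sigma_\Phi$. ∎

### 2.3. Applying equivariant obstruction theory

We have no useful control over the topology of $\Sigma_\Phi$, so we need a statement about all free spaces. The next two results, and the ideas of their proofs, are due to Avvakumov, Karasev and Skopenkov [3]. We include proofs for completeness. Put $S:=S(W_n^{\oplus2})$.

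**Lemma 2.3.** *If $n$ is not a prime power, there is an $\mathfrak S_n$-equivariant map $h\colon S\to S$ of degree zero.*

*Proof.* Let $p$ be a prime, and let $p^v$, $v\ge0$, be its largest power dividing $n$. Then $p^v<n$, and $p\nmid\binom n{p^v}$ by Lucas' theorem. So the numbers $\binom nk$, $0<k<n$, have greatest common divisor $1$. Choose integers $0<k_u<n$, with repetitions allowed, and signs $\varepsilon_u$ such that
$$1+\sum_u\varepsilon_u\binom n{k_u}=0.$$

The fixed point set of $H_u=\mathfrak S_{k_u}\times\mathfrak S_{n-k_u}$ in $S$ is a circle, all of whose points have stabilizer exactly $H_u$. Choose points $x_u$ on these circles in pairwise different orbits. Choose closed round balls $B_u$ around them, so small that all translates $gB_u$, $g\in\mathfrak S_n/H_u$, are pairwise disjoint. Let $B_u'\subset B_u$ be the concentric ball of half the radius.

Let $h$ be the identity outside the translates of the $B_u$. On $B_u\setminus\operatorname{int}B_u'$ let $h$ stretch the shell radially onto $B_u$, fixing $\partial B_u$ and sending $\partial B_u'$ to $x_u$. On $B'_u$ let $h$ wrap the ball radially once around $S$, sending the center to $-x_u$ and the boundary to $x_u$.

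These maps are $H_u$-equivariant. So is the reflection that reverses the tangent direction of the fixed circle at $x_u$. Precomposing with it on $B_u'$ if necessary, we may assume that $h$ has local degree $\varepsilon_u$ in the interior of $B_u'$. Now extend $h$ equivariantly to the translates.

A point outside all the balls has itself as a preimage, and one more preimage in each $gB'_u$, of local degree $\varepsilon_u$. Thus $\deg h=1+\sum_u\varepsilon_u\binom n{k_u}=0$. ∎

**Proposition 2.4.** *If $n$ is not a prime power, then every compact metric space $Z$ with a free $\mathfrak S_n$-action has an equivariant map to $S$.*

*Proof.* A partition of unity on $Z/\mathfrak S_n$, subordinate to a finite trivializing cover, gives an equivariant map from $Z$ to a finite join $\mathfrak S_n*\dots*\mathfrak S_n$. We may therefore assume that $Z$ is a finite free $\mathfrak S_n$-CW complex.

An equivariant map exists on the $0$-skeleton. Suppose that $f$ is an equivariant map on the $j$-skeleton. The map $h$ of Lemma 2.3 is null-homotopic as a non-equivariant map. So $h\circ f$ is null-homotopic on the boundary of every $(j+1)$-cell; that is, its obstruction cocycle vanishes. Extend $h\circ f$ over one cell in each orbit, then equivariantly, and continue by induction. ∎

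## 3. A linear model for the space of convex partitions

A convex partition into $n$ cells can have $\binom n2$ separating hyperplanes, and each of them has $d$ parameters. We show that only $n-1$ of them are free, up to a number of parameters that does not depend on $d$. For the general theory of spaces of convex partitions of $\mathbb R^d$, see León and Ziegler [12].

### 3.1. Walls

Let $P$ be a convex partition of $K$. For $i\neq j$, the set $P_i\cap P_j$ is a *wall* if it has dimension $d-1$. Its relative interior then lies in $\operatorname{int}K$, and its affine hull separates $P_i$ from $P_j$.

Let $\ell_{ij}$ be the affine function that vanishes on this wall, is non-negative on $P_i$, and has a coefficient vector of norm one in $\mathbb R^{d+1}$. We call it a *wall function of $P_i$*. Note that $\ell_{ji}=-\ell_{ij}$.

**Lemma 3.1.**

1. *$P_i=\{x\in K:\ell(x)\ge0\text{ for all wall functions }\ell\text{ of }P_i\}$.*
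2. *Near a point $x\in P_i\cap\operatorname{int}K$, the cell $P_i$ agrees with $x+T_i$, where $T_i$ is the polyhedral cone defined by the linear parts of those $\ell_{ij}$ whose walls contain $x$. The cones $T_i$ of the cells containing $x$ cover $\mathbb R^d$ and have disjoint interiors.*
3. *If a cell belongs to two convex partitions of $K$, it has the same set of wall functions in both.*

*Proof.* (1) The right-hand side is a convex body containing $P_i$. If it is larger, it has an interior point $y\notin P_i$. Choose $z\in\operatorname{int}P_i$ so that the segment $[z,y]$ misses all intersections $P_i\cap P_j$ of dimension at most $d-2$. The segment leaves $P_i$ at a point of another cell $P_j$, hence at a point of a wall. This is impossible, since $\ell_{ij}$ is positive at both $z$ and $y$.

(2) Apply (1) to the partition induced on a small ball around $x$ that meets only cells containing $x$.

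(3) Let $C$ be a cell of both $P$ and $Q$, and let $W$ be a wall of $C$ in $Q$. The relative interior of $W$ lies in $\partial C\cap\operatorname{int}K$, so it is covered by the other cells of $P$. One of them meets $W$ in a set of dimension $d-1$. This gives a wall of $C$ in $P$ with the same affine hull. ∎

### 3.2. The rank of the walls

The following bound is a geometric analogue of Tarsi's lemma, which says that a minimal unsatisfiable formula has more clauses than variables [1].

**Theorem 3.2.** *Let $P$ be a convex partition of $K$ into $n$ cells. One can select, for each $i<n$, a wall function $\ell_i$ of $P_i$ so that every wall function of $P$ lies in the linear span of $\ell_1,\dots,\ell_{n-1}$.*

*Proof.* We sweep the partition by the sublevel sets of a generic convex function.

**The sweeping function.** Choose a polytope $\Pi\subset\operatorname{int}K$ whose interior meets the interior of every cell and the relative interior of every wall. Let $\phi_0$ be minus the sum of the logarithms of the affine functions defining the facets of $\Pi$. On $\operatorname{int}\Pi$ it has a positive definite Hessian, and it tends to infinity at $\partial\Pi$. For $o\in\operatorname{int}\Pi\cap\operatorname{int}P_n$ put $\phi:=\phi_0-d\phi_0(o)$. This function attains its minimum at $o$.

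A *flat* is a non-empty intersection of affine hulls of walls, or $\mathbb R^d$ itself. We choose $o$ so that the following holds.

> (G) If $A\subsetneq A'$ are flats and $x\in A\cap\operatorname{int}\Pi$, then $d\phi(x)$ does not vanish on the direction space of $A'$.

Indeed, (G) fails for $A,A'$ only if $d\phi_0(o)=d\phi_0(x)+\eta$, where $x\in A\cap\operatorname{int}\Pi$ and $\eta$ annihilates the direction space of $A'$. These covectors form a smooth image of a manifold of dimension $\dim A+d-\dim A'<d$. Since $o\mapsto d\phi_0(o)$ is an open map, a suitable $o$ exists.

For a wall $W$ let $x_W$ be the unique minimum point of $\phi$ on $W\cap\operatorname{int}\Pi$. Define $x_i$ for the cell $P_i$ in the same way. We process the distinct points among the $x_W$ in order of non-decreasing value of $\phi$. At each such point $x$ we select at most one function, and it is a wall function of a cell $P_j$ with $x_j=x$. After this step, the functions of all walls through $x$ will lie in the span of the functions selected so far.

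This will prove the theorem. Different steps use different cells, and $P_n$ is never used, because $x_n=o$ lies on no wall. For the cells $P_i$, $i<n$, that are not used, select any wall function.

**One step.** Translate so that $x=0$, put $\lambda:=d\phi(0)$, and use the cones $T_i$ of Lemma 3.1(2). Call a wall or a cell through $0$ *old* if its minimum point is not $0$. By convexity, this holds if and only if its cone contains a vector on which $\lambda$ is negative. The functions of the old walls are already in the span.

Let $A$ be the common kernel of the functions of all walls through $0$. Let $L\supseteq A$ be the common kernel of the functions of the old walls, with $L=\mathbb R^d$ if there are none. If $L=A$, there is nothing to select. Assume that $L\ne A$. By (G) we have $\lambda|_L\ne0$.

*Claim. The cone $T_i$ of an old cell contains every $v\in L$ with $\lambda(v)<0$.*

Choose $p\in\operatorname{int}T_i$ with $\lambda(p)<0$, such that the line $p+\mathbb Rv$ misses all intersections $T_i\cap T_j$ of dimension at most $d-2$. Suppose that the ray $p+\mathbb R_{\ge0}v$ leaves $T_i$ at a point $w$. Then $w$ lies in the cone $T_i\cap T_j$ of a wall, and this wall is old since $\lambda(w)<0$. Hence $\ell_{ij}(v)=0$, which gives $0=\ell_{ij}(w)=\ell_{ij}(p)>0$. So the ray stays in $T_i$, and $v\in T_i$. This proves the claim.

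Next, some old cell $P_i$ has a wall through $0$ with $\ell_{ij}|_L\ne0$. Otherwise the cones of the old cells would be invariant under translations by $L$. Their union contains $\{\lambda<0\}$, so it would contain $\{\lambda<0\}+L=\mathbb R^d$. Then all cells through $0$ would be old, and the functions of all walls through $0$ would vanish on $L$, contrary to $L\ne A$.

By the claim, this $\ell_{ij}$ is non-negative on $L\cap\{\lambda<0\}$. Thus $\ell_{ij}|_L$ is a negative multiple of $\lambda|_L$. In particular $\lambda$ vanishes on the flat $L\cap\ker\ell_{ij}\supseteq A$, and (G) forces
$$L\cap\ker\ell_{ij}=A.$$
So $\ell_{ij}$ and the functions of the old walls span all linear functions that vanish on $A$.

Finally, take $v\in L$ with $\lambda(v)<0$. Then $\ell_{ji}(v)<0$, so $v\notin T_j$. By the claim $P_j$ is not old, that is, $x_j=0$. We select $\ell_{ji}$ for the cell $P_j$. ∎

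### 3.3. Pairs of partitions with common cells

For $1\le s\le n-2$ put
$$Y_s:=\{(P,Q)\in\mathcal P\times\mathcal P:P_i=Q_i\text{ for }1\le i\le s\}.$$

**Proposition 3.3.** *If $d\ge n-2$, the Hausdorff dimension of $Y_s$ is at most $(2n-2-s)d+(n-2)^3$.*

*Proof.* To a pair $(P,Q)\in Y_s$ assign the list of its wall functions, which are points of the unit sphere $S^d$. The *type* of the pair records three things:

- which pairs of cells form walls in $P$ and in $Q$;
- a selection for $P$ and a selection for $Q$, as in Theorem 3.2;
- for each wall function of $Q_i$ with $i\le s$, a wall function of $P_i$ equal to it, as in Lemma 3.1(3).

There are finitely many types. The lists of a fixed type lie in the semialgebraic set defined by the corresponding equalities and span conditions. We bound its dimension by counting parameters; see [9] for the dimension theory of semialgebraic sets.

A selected wall contributes at most $d$ parameters. Any other wall has a unit vector in the span of $n-1$ given vectors as its function, and contributes at most $n-2\le d$ parameters. The partition $P$ has at most $\binom n2$ walls, of which at most $n-1$ are selected. So it contributes at most
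$$(n-1)d+\binom{n-1}2(n-2).$$

The walls of $Q_1,\dots,Q_s$ contribute nothing further. There are at most $\binom{n-s}2$ other walls in $Q$. At most $n-1-s$ of these are selected, since they can be selected only for $Q_{s+1},\dots,Q_{n-1}$. So $Q$ contributes at most
$$(n-1-s)d+\binom{n-1-s}2(n-2).$$
As $\binom{n-1}2+\binom{n-2}2=(n-2)^2$, the total is at most $(2n-2-s)d+(n-2)^3$. This also bounds the Hausdorff dimension of the set of lists.

It remains to check that, within one type, the cells are Lipschitz functions of the list. Put $R=\max_{x\in K}(1+|x|^2)^{1/2}$. A wall function $\ell$ has a zero in $K$, so $|\nabla\ell|\ge1/R$. At a point of $K$ where $\ell$ and $\ell'$ differ in sign, we have $|\ell|\le R\|\ell-\ell'\|$. All such points therefore lie in a slab of width $2R^2\|\ell-\ell'\|$. By Lemma 3.1(1), the cells are Lipschitz with respect to $\delta$. Lipschitz maps do not increase Hausdorff dimension. ∎

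## 4. Proofs

### 4.1. Proof of Theorem 1.3

Condition (1) gives $d\ge b>(n-2)^3\ge n-2$, so Proposition 3.3 applies.

The *overlap graph* of two collections of cells is the bipartite graph in which $P_i$ and $Q_j$ are adjacent if their interiors meet. Let $Z_s\subseteq Y_s$ be the set of pairs for which the overlap graph of $P_{s+1},\dots,P_n$ and $Q_{s+1},\dots,Q_n$ is connected. It is open in the compact space $Y_s$.

**Lemma 4.1.** *If $\Phi$ is not separating, then $\Sigma_\Phi\times\Sigma_\Phi$ meets $Z_s$ for some $1\le s\le n-2$.*

*Proof.* Let $P,Q\in\Sigma_\Phi$ have a common cell without being reorderings of each other. Then $\Phi$ takes the same value on all cells of $P$ and $Q$.

Consider a component of the overlap graph of $P$ and $Q$, with cells $P_i$, $i\in I$, and $Q_j$, $j\in J$. We have $\bigcup_I P_i=\bigcup_JQ_j$, and applying $\mu$ gives $|I|=|J|$. The components with $|I|=1$ are exactly the common cells. Hence some component has $2\le|I|\le n-1$.

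In $P$, replace the cells indexed by $I$ with the cells $Q_j$, $j\in J$. The result $Q'$ lies in $\Sigma_\Phi$. After reordering, $(P,Q')\in Z_s$ with $s=n-|I|$. ∎

We now use a Baire category argument in the Banach space
$$\mathcal B:=C(K)^a\times C(X)^b.$$
An element $\Psi=(g,f)$ consists of $a$ densities and $b$ functions. Write $\nu_g(C)=\int_Cg\in\mathbb R^a$.

Fix $s$ and put $m:=2n-s$. For $z=(P,Q)\in Z_s$, list the cells $P_1,\dots,P_n,Q_{s+1},\dots,Q_n$ as $E_1(z),\dots,E_m(z)$. They are pairwise distinct, since an equality $P_i=Q_j$ with $i,j>s$ would disconnect the overlap graph. Define
$$\tau_\Psi(z):=\Big(\big(\nu_g(E_k)-\nu_g(E_1)\big)_{k=2}^{m-1},\ \big(f(E_k)-f(E_1)\big)_{k=2}^m\Big)\in\mathbb R^M,$$
where $M=(m-2)a+(m-1)b$. The map $\tau_\Psi$ depends linearly on $\Psi$. It vanishes at $(P,Q)$ if both partitions equalize $(\nu_g,f)$. Since $m-2\le2n-3$, condition (1) gives
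$$M=(m-2)d+b-(m-2)(d-a-b)>(2n-2-s)d+(n-2)^3.\tag{2}$$

**Lemma 4.2.** *Every $z_0\in Z_s$ has a compact neighborhood $N\subseteq Z_s$ such that the set of $\Psi\in\mathcal B$ for which $\tau_\Psi$ has no zero on $N$ is open and dense.*

*Proof.* We first find $N$ and a linear map $\mathbb R^M\to\mathcal B$, $y\mapsto\Psi_y$, with
$$\tau_{\Psi_y}(z)=y\qquad\text{for all }z\in N.\tag{3}$$

For the functions $f$, choose continuous functions $\beta_k$ on $X$ that equal $1$ near $E_k(z_0)$ and $0$ near the other cells of $z_0$. Linear combinations of them realize any prescribed values $f(E_1),\dots,f(E_m)$, simultaneously for all $z$ near $z_0$.

For the densities $g$, choose a spanning tree of the overlap graph of $z_0=(P,Q)$, rooted at $E_m=Q_n$. For each edge $P_iQ_j$ of the tree choose a closed ball in $\operatorname{int}P_i\cap\operatorname{int}Q_j$. Also choose a closed ball in the interior of each of the $s$ common cells. For $z$ near $z_0$, every ball still lies in the interiors of the corresponding cells of $z$.

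Let $g$ be a linear combination of continuous densities of total integral one supported in these balls. For a common cell, $\nu_g$ is the coefficient of its ball. For any other cell, $\nu_g$ is the sum of the coefficients of the incident tree edges. Working from the leaves towards the root, we can prescribe $\nu_g(E_1),\dots,\nu_g(E_{m-1})$ arbitrarily and linearly. This proves (3) for a sufficiently small compact neighborhood $N$.

Openness follows from the compactness of $N$. For density, we may start from $\Psi=(g,f)$ with $f$ Lipschitz, because Lipschitz functions are dense in $C(X)$. The map $\nu_g$ is Lipschitz since $g$ is bounded. By Proposition 3.3 and (2), the set $\tau_\Psi(N)$ has Hausdorff dimension less than $M$. So there are arbitrarily small vectors $y\notin\tau_\Psi(N)$. By (3), the map $\tau_{\Psi-\Psi_y}=\tau_\Psi-y$ has no zero on $N$. ∎

Countably many such neighborhoods cover $Z_1,\dots,Z_{n-2}$. By Baire's theorem, the set of $\Psi$ for which $\tau_\Psi$ has no zero on any $Z_s$ is dense in $\mathcal B$. Choose such a $\Psi=(g,f)$ in the open set where all $a$ densities are positive, and extend $f$ to $\mathcal K^d$. By Lemma 4.1, the family $\Phi=(\nu_g,f)$ is separating. ∎

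### 4.2. Proof of Theorem 1.4

Let $\Phi$ be the separating family from Theorem 1.3. If $\Sigma_\Phi$ is empty, add any two functions. Otherwise Proposition 2.4 gives an equivariant map $\theta\colon\Sigma_\Phi\to S(W_n^{\oplus2})$. By Proposition 2.2 there is a pair $\chi$ of continuous functions with $\psi_\chi=\theta$ on $\Sigma_\Phi$.

The first summand of $\psi_\Phi\oplus\psi_\chi$ is non-zero outside $\Sigma_\Phi$, and the second is non-zero on $\Sigma_\Phi$. So no equipartition equalizes $\Phi\cup\chi$. ∎

### 4.3. Proof of Theorem 1.5 and Corollary 1.6

For part (1), take $b=t(n)-2$ and $a=d-1-t(n)\ge0$. Then $d-a-b=3$ and
$$b=(n-2)^3+6n-8>(n-2)^3+3(2n-3).$$
Theorem 1.4 gives $d-1-t(n)$ masses and $t(n)$ further functions.

For part (2), take $a=0$ and let $b$ be the least integer with $(2n-2)b>(2n-3)d+(n-2)^3$. This is the second inequality in condition (1), and $b\le d$ because $(n-2)^3<d$. Theorem 1.4 gives $b+2$ functions, as claimed.

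Corollary 1.6 follows from Theorem 1.5 and the theorem of [8, 11] that the conjecture holds whenever $n$ is a prime power. ∎

### 4.4. Proof of Corollary 1.7

Let $\mu$ be the normalized volume on $K$. Let $X_0\subseteq X$ be the compact set of cells that occur in equipartitions. We show that congruent members of $X_0$ are equal.

Let $C,C'\in X_0$, and let $\gamma$ be an isometry with $\gamma C=C'$. The cell $C$ has at most $n-1<d$ wall functions, so all of them are constant on some line through an interior point of $C$. This line meets $\partial K$ in a point where they are all positive. By Lemma 3.1(1), $\partial C$ contains a non-empty open subset $U$ of $\partial K$.

The set $\gamma U\subseteq\partial C'$ lies in the union of $\partial K$ and finitely many hyperplanes. A compact connected analytic hypersurface meets a hyperplane in a nowhere dense subset, so $\gamma U\subseteq\partial K$. The compact connected analytic hypersurfaces $\gamma(\partial K)$ and $\partial K$ thus share an open piece, and therefore coincide. Hence $\gamma$ is the identity and $C=C'$.

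Consequently $X_0$ embeds as a compact subset of the metric space of congruence classes of convex bodies. Restrict the $d-1$ functions of Theorem 1.5(1) to $X_0$, and extend them to that space by Tietze's theorem. The resulting functions on $\mathcal K^d$ are continuous and isometry-invariant, and they have the same values as before on the cells of every equipartition. So no equipartition equalizes them. ∎
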